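\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algorithmic}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sG}{\mathcal{G}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\PC}{\mathsf{PC}}
\newcommand{\Plant}{\mathsf{Plant}}
\newcommand{\Cancel}{\mathsf{Cancel}}
\newcommand{\Step}{\mathsf{Step}}
\newcommand{\mono}{\mathsf{mono}}
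\newcommand{\rt}{\mathsf{root}}

\title{The Average-Case Complexity of Certifying\\ the Chromatic Number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The chromatic number of the random graph $G(n,1/2)$ is about $n/(2\log_2 n)$, but the best lower bound known to be certifiable in polynomial time has order $\sqrt n$. Kothari, Vempala, Wein, and Xu~\cite{KVWX} conjectured that $\sqrt n$ is the threshold for low-degree polynomials, and proved hardness above $n^{2/3}$. The obstacle to going further is that the known ways of planting a coloring with fewer colors are exposed by counting small subgraphs.

We prove this conjecture, and we prove the analogous statement for all polynomial-time algorithms under the planted clique conjecture. Unconditionally, for an absolute constant $C$ and all $n$ and $D$, we show that there is a random $n$-vertex graph that is always $\lceil C^{\sqrt D}\sqrt n\rceil$-colorable and whose edges are unbiased and exactly $D$-wise independent. Hence refuting $n^{1/2+\epsilon}$-colorability requires degree $\Omega(\epsilon^2\log^2 n)$, which is the optimal order for fixed $\epsilon$. Assuming the planted clique conjecture, we give an efficient sampler of $n^{1/2+\epsilon}$-colorable graphs that no polynomial-time test distinguishes from $G(n,1/2)$. Under that conjecture the spectral certificate is therefore optimal up to a factor $n^{o(1)}$, and so is the ratio of the expected polynomial-time approximation algorithm of Krivelevich and Vu~\cite{KV}.
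\end{abstract}

\section{Introduction}

\subsection{Chromatic Number of Random Graphs}

A graph $G$ is \emph{$q$-colorable} if its vertices can be partitioned into at most $q$ independent sets, and the least such $q$ is the \emph{chromatic number} $\chi(G)$. For $G\sim G(n,1/2)$ we have $\chi(G)=(1+o(1))\,n/(2\log_2 n)$ with high probability~\cite{Bol}. An upper bound on $\chi(G)$ is witnessed by a coloring. The lower bound comes from a union bound, which gives no efficient way to check it on a particular graph. This leads to the following task, also called \emph{refuting $q$-colorability}.

\begin{problem}[Coloring certification]\label{prob:cert}
Given an $n$-vertex graph $G$ and a number $q$, answer ``certified'' or ``unknown''. A $q$-colorable graph must never be certified, and $G\sim G(n,1/2)$ must be certified with high probability.
\end{problem}

\noindent One eigenvalue computation solves Problem~\ref{prob:cert} for $q\le b\sqrt n$ with any constant $b<1/2$ (Algorithm~\ref{alg:spectral}). No polynomial-time algorithm is known for $q\gg\sqrt n$. The same barrier appears in approximation: Krivelevich and Vu~\cite{KV} color every graph within a factor $O(\sqrt n/\log n)$ of optimal, in time that is polynomial in expectation over $G(n,1/2)$.

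Evidence for hardness has come from restricted models of computation. Sum-of-squares lower bounds for $q\ge n^{1/2+\epsilon}$ were proved by Kothari and Manohar~\cite{KM} for one formulation of coloring, and by Potechin and Xu~\cite{PX} for the standard one. Kothari, Vempala, Wein, and Xu~\cite{KVWX} defined refutation by low-degree polynomials. They showed that degree $O(\log n)$ suffices in the spectral range, and that degree $o((\log n/\log\log n)^2)$ fails for $q\ge n^{2/3+\epsilon}$. They conjectured that the true exponent is $1/2$, and showed that this is equivalent to the existence of a quieter way to plant a coloring. To our knowledge this gap has remained open, and no reduction from planted clique to Problem~\ref{prob:cert} was known. Such a reduction is not immediate, because a certificate that $\chi(G)$ is large need not rule out one large independent set.

\subsection{Our Contributions}

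We show that $1/2$ is the correct exponent in two senses.

First, assuming the planted clique conjecture, no polynomial-time algorithm solves Problem~\ref{prob:cert} for $q=n^{1/2+\epsilon}$, even with inverse-polynomial success probability (Theorem~\ref{thm:reduction} and Corollary~\ref{cor:cert}). Under the same assumption, the approximation ratio of~\cite{KV} cannot be improved to $n^{1/2-\epsilon}$.

Second, with no assumption, we prove the conjecture of~\cite{KVWX} (Theorem~\ref{thm:indep} and Corollary~\ref{cor:lowdeg}). We lower their exponent from $2/3$ to $1/2$, and raise their degree to the optimal order $\log^2 n$. Our planted distribution also matches the low-degree moments of $G(n,1/2)$ exactly, where theirs matches them approximately.

We start from the approach that Ding, Kunisky, Wein, and Bandeira~\cite{DKWB}, building on~\cite{BKW}, used for the restricted isometry property. They hide a violation of the property by means of a negative spike, and measure its visibility with the low-degree likelihood ratio. A planted coloring is plainly visible to that ratio, so we use the ratio to design a negative perturbation of the graph that cancels the visible part. In the reduction we cancel after planting each color class. In the unconditional result we cancel in advance, by planting into a graph whose moments have been shifted in the opposite direction.

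\subsection{Quiet Planting and Hardness of Coloring Certification}\label{sec:quiet}

Let $E=\binom{[n]}2$. We encode a graph as $X\in\{\pm1\}^E$, where $X_e=+1$ means that $e$ is a \emph{non-edge}. Then $\QQ=G(n,1/2)$ is the uniform distribution. Both lower bounds use the following observation.

\medskip
\noindent\textbf{A solution to Problem~\ref{prob:cert} distinguishes $\QQ$ from every distribution $\PP$ that is supported on $q$-colorable graphs.}
\medskip

\noindent It is therefore enough to find one such $\PP$ that is hard to tell from $\QQ$. We will build it from the planted clique model, which we write for the complement graph.

\begin{definition}[Planted clique model]
To sample from $\PC(n,K)$, draw $X\sim\QQ$ and an independent uniform $K$-element set $S_0\subseteq[n]$, and reset $X_e=+1$ for all $e\subseteq S_0$.
\end{definition}

\begin{conjecture}[Planted clique]\label{conj:pc}
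For every constant $\delta\in(0,1/2)$ and every randomized polynomial-time test, the acceptance probabilities under $\PC(n,\lfloor n^{1/2-\delta}\rfloor)$ and under $\QQ$ differ by $o(1)$.
\end{conjecture}

\noindent This is a standard assumption in average-case reductions; see~\cite{BBH}, and see~\cite{HS} for equivalences among its usual formulations.

A coloring with classes of size $k\approx n^{1/2-\epsilon}$ needs about $n/k$ independent sets. A hybrid argument, credited to Bresler in~\cite{KVWX}, hides a constant number of them. It cannot hide $n/k$ of them: one set is detected with advantage about $k^2/n$ by counting edges, and these advantages accumulate. The following outline shows how we avoid this. Its three items are made precise in Lemmas~\ref{lem:visible}, \ref{lem:cancel}, and~\ref{lem:color}.

\begin{proposition}[Informal]\label{prop:informal}
Let $L$ be a constant-degree truncation of the likelihood ratio of one planted independent set of size about $k\le n^{1/2-\Omega(1)}$.
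\begin{itemize}
\item[(1)] Under Conjecture~\ref{conj:pc}, efficient tests cannot tell the planted model from the signed measure $L\,d\QQ$, up to an error that can be made any inverse polynomial.
\item[(2)] An efficient random map sends $L\,d\QQ$ to $\QQ$, up to negligible error, and flips each pair with probability $o(1/n)$.
\item[(3)] If we alternate planting with this map $(n/k)\log^2 n$ times, the planted sets cover all vertices and each of them stays nearly independent.
\end{itemize}
\end{proposition}

\subsection{The Low-Degree Likelihood Ratio}\label{sec:ldlr}

For $\alpha\subseteq E$ write $X^\alpha=\prod_{e\in\alpha}X_e$. These monomials are an orthonormal basis of $L^2(\QQ)$. The projection of $d\PP/d\QQ$ onto polynomials of degree at most $D$ is the \emph{low-degree likelihood ratio}
\[
L^{\le D}(X)=\sum_{|\alpha|\le D}\EE_{Y\sim\PP}[Y^\alpha]\,X^\alpha .
\]
A bound on its norm for some $D\gg\log n$ is commonly taken as evidence that $\PP$ and $\QQ$ are hard to distinguish~\cite{Hop,KWB}. The smallest possible norm is $1$. It is attained exactly when $\PP$ is \emph{$D$-wise independent}, meaning that any $D$ or fewer coordinates are independent and uniform.

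Following~\cite{KVWX}, consider polynomials $f$ with $f\ge1$ on every $q$-colorable graph. Such an $f$ \emph{strongly separates} $\QQ$ from $q$-colorability if $\EE_\QQ f^2=o(1)$. It \emph{weakly separates} them if $\EE_\QQ f=0$ and $\EE_\QQ f^2=O(1)$. In either case, $f(X)<1$ is a certificate that $\chi(X)>q$.

We do not assume any general conjecture relating low-degree polynomials to efficient algorithms. Some conjectures of that kind are false~\cite{BHJK}, which is one reason to want a reduction as well.

\paragraph{Organization.}
Section~\ref{sec:main} states our results and the matching upper bounds. Section~\ref{sec:reduction} gives the reduction, and Section~\ref{sec:lowdeg} proves the unconditional lower bound. These two sections can be read independently.

\paragraph{Notation.}
Asymptotic notation refers to $n\to\infty$, and logarithms are natural unless a base is shown. A quantity is \emph{negligible} if it is $O(n^{-c})$ for every constant $c$. We view $\alpha\subseteq E$ as a graph without isolated vertices, with vertex set $V(\alpha)$ of size $v(\alpha)$. Symmetric difference is written $\oplus$, so that $X^\alpha X^\beta=X^{\alpha\oplus\beta}$. Norms $\|\cdot\|_p$ are taken under the uniform distribution, and $y_+=\max(y,0)$.

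\section{Main Results}\label{sec:main}

Our first theorem carries out the outline in Proposition~\ref{prop:informal}.

\begin{theorem}\label{thm:reduction}
Assume Conjecture~\ref{conj:pc}, and fix $\epsilon\in(0,1/2)$ and $c>0$. There is a randomized algorithm, running in time polynomial in $n$, that always outputs an $n$-vertex graph together with a proper coloring using at most $n^{1/2+\epsilon}$ colors. The law $\PP$ of the graph satisfies
\[
\bigl|\PP[\sA\text{ accepts}]-\QQ[\sA\text{ accepts}]\bigr|=O(n^{-c})
\]
for every randomized polynomial-time test $\sA$.
\end{theorem}

\noindent The proof is in Section~\ref{sec:reduction}. The sampler does not depend on $\sA$.

\begin{corollary}\label{cor:cert}
Assume Conjecture~\ref{conj:pc}, and fix $\epsilon\in(0,1/2)$.
\begin{itemize}
\item[(a)] A randomized polynomial-time algorithm that never certifies a graph with $\chi\le n^{1/2+\epsilon}$ certifies $G(n,1/2)$ with negligible probability.
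\item[(b)] No algorithm properly colors every $n$-vertex graph $G$ with at most $n^{1/2-\epsilon}\chi(G)$ colors and has polynomial expected running time on $G(n,1/2)$.
\end{itemize}
\end{corollary}

\begin{proof}
In (a), the algorithm never certifies a sample from $\PP$, so we may apply Theorem~\ref{thm:reduction} for each $c$. For (b), run the supposed algorithm for twice its expected time bound, and certify if it halts having used more than $n^{1-\epsilon/2}$ colors. A certified graph has $\chi>n^{1/2+\epsilon/2}$. By Markov's inequality and the typical value of $\chi$, a graph from $\QQ$ is certified with probability at least $1/2-o(1)$. This contradicts (a) with $\epsilon/2$ in place of $\epsilon$.
\end{proof}

Our second theorem is unconditional and holds for all values of the parameters.

\begin{theorem}\label{thm:indep}
There is an absolute constant $C>1$ such that, for all integers $n\ge2$, $D\ge1$, and $q\ge C^{\sqrt D}\sqrt n$, some $D$-wise independent distribution $\PP$ on $\{\pm1\}^E$ is supported on $q$-colorable graphs. For this distribution, $L^{\le D}\equiv1$.
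\end{theorem}

\begin{corollary}\label{cor:lowdeg}
Let $\epsilon>0$, $q\ge n^{1/2+\epsilon}$, and $1\le D\le(\epsilon\log n/\log C)^2$. If a polynomial $f$ of degree at most $D$ satisfies $f\ge1$ on all $q$-colorable graphs, then $\EE_\QQ f\ge1$. In particular, $f$ neither strongly nor weakly separates $\QQ$ from $q$-colorability.
\end{corollary}

\begin{proof}
We have $C^{\sqrt D}\le n^\epsilon$, so Theorem~\ref{thm:indep} gives $\EE_\QQ f=\EE_\PP f\ge1$.
\end{proof}

\noindent Here $\epsilon$ may depend on $n$. For example, degree $O(\log n)$ already fails at $q=\sqrt n\,e^{O(\sqrt{\log n})}$.

Theorem~\ref{thm:indep} rests on the following solution to a moment problem. Let $\sG=\{\alpha\subseteq E:1\le|\alpha|\le D\}$. Call $m:\sG\to\RR$ \emph{multiplicative} if $m(\alpha)$ is the product of the values of $m$ on the connected components of $\alpha$.

\begin{theorem}\label{thm:moments}
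There is an absolute constant $C_0>1$ such that the following holds for all $n\ge2$ and $D\ge1$, with $\lambda=C_0^{-\sqrt D}n^{-1/2}$. Suppose $m:\sG\to\RR$ is multiplicative and $|m(\alpha)|\le\lambda^{v(\alpha)-1}$ for every connected $\alpha\in\sG$. Then there is a random $W\in\{\pm1\}^E$ with $\EE W^\alpha=m(\alpha)$ for all $\alpha\in\sG$.
\end{theorem}

\noindent We prove Theorems~\ref{thm:indep} and~\ref{thm:moments} in Section~\ref{sec:lowdeg}. That proof uses a fixed point theorem and does not provide an efficient sampler. The scale $n^{-1/2}$ in Theorem~\ref{thm:moments} is optimal for $D\ge2$. Indeed, if $\EE W^\alpha=-\lambda^2$ for all two-edge paths $\alpha$, then $0\le\EE(\sum_{e\ni1}W_e)^2=(n-1)(1-(n-2)\lambda^2)$.

\begin{remark}[Relation to hardness amplification for planted clique]
Nagda and Raghavendra~\cite{NR}, following Hirahara and Shimizu~\cite{HS}, showed under the planted clique conjecture that low-degree polynomials are optimal distinguishers. They deduced that a reweighted model hides a single clique with advantage $n^{-c}$. Lemma~\ref{lem:visible} is a version of their result and uses their argument. Our new step is to replace reweighting by a map that barely changes its input, and so can be iterated without destroying the sets planted earlier. Bresler and Jiang~\cite{BJ} previously used edge flips to remove triangle correlations while preserving a planted clique. Covering the vertices by many overlapping independent sets appears, for pseudo-distributions, in~\cite{KM}.
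\end{remark}

For comparison we recall the matching upper bounds, which are known. View $X$ as a symmetric matrix with zero diagonal. Testing it on the indicator of an independent set of size $s$ gives $\lambda_{\max}(X)\ge s-1$, and hence $\chi(X)\ge n/(1+\lambda_{\max}(X))$.

\begin{algorithm}[H]
\caption{Spectral certification that $\chi>q$}\label{alg:spectral}
\begin{algorithmic}[1]
\REQUIRE A graph $X\in\{\pm1\}^E$ and a number $q$.
\STATE Answer ``certified'' if $1+\lambda_{\max}(X)<n/q$, and ``unknown'' otherwise.
\end{algorithmic}
\end{algorithm}

\noindent Under $\QQ$ we have $\lambda_{\max}(X)=(2+o(1))\sqrt n$ with high probability~\cite{FK}. Thus Algorithm~\ref{alg:spectral} succeeds for $q\le b\sqrt n$ with constant $b<1/2$, and it has a version of degree $O(\log n)$~\cite{KVWX}. The exponent $1/2$ in both corollaries is therefore optimal.

The order $\log^2n$ in Corollary~\ref{cor:lowdeg} is optimal too, for fixed $\epsilon<1/2$. With $s=\lceil3\log_2n\rceil$, the number of independent $s$-sets is a polynomial of degree $\binom s2$. It has mean $o(1)$ under $\QQ$ and is at least $1$ whenever $\chi\le n/s$.

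\begin{remark}[Relation to limited independence and other quiet plantings]
Alon and Nussboim~\cite{AN} observed that $O(\log^2n)$-wise independence suffices to force $\chi=\Omega(n/\log n)$ with high probability. By Theorem~\ref{thm:indep}, $o(\log^2n)$-wise independence still allows $\chi\le n^{1/2+o(1)}$. Quiet plantings have also been designed for colorings of sparse random regular graphs~\cite{BBKMW} and for a single independent set in graphs and hypergraphs~\cite{KLPR}.
\end{remark}

\section{Proof for the Reduction from Planted Clique}\label{sec:reduction}

Here we prove Theorem~\ref{thm:reduction}. We use the hypercontractive inequality~\cite[Chapter~9]{OD}: a polynomial $f$ of degree at most $D$ in independent uniform signs satisfies $\|f\|_p\le(p-1)^{D/2}\|f\|_2$ for $p\ge2$. With $p=4$ and the Paley--Zygmund inequality, it gives
\begin{equation}\label{eq:pz}
\Pr\bigl[|f|\ge\tfrac12\|f\|_2\bigr]\ge\tfrac9{16}\,9^{-D}.
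\end{equation}

We may assume that $\epsilon$ is rational and $c$ is an integer. Set
\[
K=\lfloor n^{1/2-\epsilon/4}\rfloor,\quad \tau=\frac1{\lceil n^{\epsilon/4}\rceil},\quad k=\tau K,\quad
\eta=\frac1{\lceil n^{1+\epsilon/2}\rceil},\quad \gamma=n^{-c-1},\quad d=\Bigl\lceil\frac{8(c+1)}\epsilon\Bigr\rceil .
\]
Then $d$ is a constant, $k=\Theta(n^{1/2-\epsilon/2})$, $k^2/n\le n^{-\epsilon}$, and $\tau^{d+1}=o(\gamma^2)$. All random choices below have efficiently computable rational probabilities. Implementing them with fair bits adds only a negligible error.

The random map $\Plant$ draws a uniform $K$-set $S_0$, forms $S$ by keeping each element of $S_0$ independently with probability $\tau$, and resets $X_e=+1$ for all $e\subseteq S$. A fixed $j$-set lies in $S$ with probability
\[
\pi_j=\tau^j\binom Kj\Big/\binom nj\le(k/n)^j .
\]
For $X\sim\QQ$ we have $\EE[\Plant(X)^\alpha]=\pi_{v(\alpha)}$. We truncate the likelihood ratio by the number of vertices:
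\[
L(X)=\sum_{\alpha:\,v(\alpha)\le d}\pi_{v(\alpha)}X^\alpha .
\]
This polynomial has degree at most $d^2$ and has $O(n^d)$ terms.

\begin{lemma}[After~\cite{NR}]\label{lem:visible}
Assume Conjecture~\ref{conj:pc}. Let $h(X)$ be the probability that a given randomized polynomial-time test accepts $X$. Then for all large $n$,
\[
\bigl|\EE_{X\sim\QQ}\,h(\Plant(X))-\EE_\QQ[Lh]\bigr|\le\gamma .
\]
\end{lemma}

\begin{proof}
Let $\Delta$ be the difference inside the absolute value. Randomly relabeling the vertices of the input to the test changes neither term, so we may assume that $h$ is invariant under relabeling. Let $h^{\rm low}=\sum_{v(\alpha)\le d}\hat h(\alpha)X^\alpha$, where $\hat h(\alpha)=\EE_\QQ[hX^\alpha]$. Since $\EE\,h^{\rm low}(\Plant(X))=\EE_\QQ[Lh]$, we have $\Delta=\EE\,(h-h^{\rm low})(\Plant(X))$.

Let $U\subseteq[n]$ contain each vertex independently with probability $\tau$. For a function $f$, let $f_U$ be its average over all coordinates $e\not\subseteq U$, and let $Tf=\EE_Uf_U$. Then $TX^\alpha=\tau^{v(\alpha)}X^\alpha$. Resampling the coordinates $e\not\subseteq U$ turns $\PC(n,K)$ into the law of $\Plant(X)$. Hence $g=T(h-h^{\rm low})$ satisfies
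\[
\EE_{\PC(n,K)}\,g=\Delta,\qquad \EE_\QQ\,g^2\le\tau^{2(d+1)}=o(\gamma^2).
\]
In particular, $|g|\le\gamma/8$ with probability $1-o(1)$ under $\QQ$.

Now consider $\PC(n,K)$. By invariance, conditioning on $S_0=[K]$ does not change the law of $g$. After this conditioning, all our functions are functions of the uniform signs $X_e$ with $e\not\subseteq[K]$, and we expand them in those signs. Let $\phi_U(\alpha)$ be the Fourier coefficients of $h_U$. They vanish unless $V(\alpha)\subseteq U$, and their squares sum to at most $1$. By Cauchy--Schwarz,
\[
\sum_{v(\alpha)>d}\bigl(\EE_U\phi_U(\alpha)\bigr)^2\le\sum_{v(\alpha)>d}\tau^{v(\alpha)}\,\EE_U\phi_U(\alpha)^2\le\tau^{d+1}.
\]
The function $Th^{\rm low}$ has no monomials with $v(\alpha)>d$. So $g=g_0+g_1$, where $g_0$ has degree at most $d^2$ and mean $\Delta$, and $\EE g_1^2=o(\gamma^2)$. If $|\Delta|>\gamma$, then $\|g_0\|_2>\gamma$. In that case \eqref{eq:pz} and Chebyshev's inequality show that $|g|\ge3\gamma/8$ with probability at least $\frac9{16}9^{-d^2}-o(1)$.

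Finally, for any input $X$ we can estimate $g(X)$ within $\gamma/16$ in polynomial time, with failure probability $o(1)$. Indeed, $Th(X)$ and each of the $O(n^d)$ coefficients of $h^{\rm low}$ is the mean of a bounded, efficiently samplable random variable. Consider the test that accepts when the estimate has absolute value at least $\gamma/4$. It distinguishes $\PC(n,K)$ from $\QQ$ with constant advantage at every large $n$ for which $|\Delta|>\gamma$. By Conjecture~\ref{conj:pc}, there are only finitely many such $n$.
\end{proof}

The next lemma removes $L$. It uses a coordinate-by-coordinate coupling, of the kind familiar from Marton's proof of concentration~\cite{Mar}.

\begin{lemma}\label{lem:cancel}
There is a polynomial-time random map $\Cancel:\{\pm1\}^E\to\{\pm1\}^E$, driven by independent uniform variables $\xi_e\in[0,1]$, with the following properties.
\begin{itemize}
\item[(a)] On every input, coordinate $e$ is flipped only if $\xi_e\le\eta$.
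\item[(b)] There is a probability density $\nu$ with respect to $\QQ$ such that $\|\nu-L\|_1$ is negligible and $\Cancel$ maps $\nu\,d\QQ$ exactly to $\QQ$.
\end{itemize}
\end{lemma}

\begin{proof}
Number the coordinates $1,\dots,|E|$, and let $L_i=\EE_\QQ[L\mid X_1,\dots,X_i]$. Then $L_0=1$ and $L_i=L_{i-1}+a_iX_i$, where $L_{i-1}$ and $a_i$ are explicit polynomials in $X_1,\dots,X_{i-1}$. Define
\[
\theta_i=\begin{cases}a_i/L_{i-1}&\text{if }L_{i-1}\ge1/2\text{ and }|a_i|\le\eta/2,\\0&\text{otherwise,}\end{cases}
\qquad\qquad \nu=\prod_i(1+\theta_iX_i).
\]
We have $|\theta_i|\le\eta$, and $\theta_i$ depends only on earlier coordinates. So $\nu$ is a probability density, under which $X_i$ has conditional mean $\theta_i$ given the earlier coordinates.

The map $\Cancel$ computes all $\theta_i$ from its input $X$. It then flips coordinate $i$ if $\theta_iX_i>0$ and $\xi_i\le|\theta_i|/(1+|\theta_i|)$. This gives (a).

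Let $X\sim\nu\,d\QQ$, and condition on $X_j$ and $\xi_j$ for all $j<i$. These determine $\theta_i$ and the first $i-1$ output coordinates. If $\theta_i=0$, output coordinate $i$ is uniform. Otherwise it equals the sign of $\theta_i$ with probability $\frac{1+|\theta_i|}2\cdot\frac1{1+|\theta_i|}=\frac12$. Hence the output has law $\QQ$.

It remains to compare $\nu$ with $L$. Counting monomials by their number of vertices gives
\[
\|L_i-1\|_2^2\le2^{d^2}\sum_{j=2}^dn^j(k/n)^{2j}=O(n^{-2\epsilon}),\qquad
\|a_i\|_2^2\le2^{d^2}\sum_{j=2}^dn^{j-2}(k/n)^{2j}=O(n^{-\epsilon}\eta^2).
\]
Let $\sE$ be the event that $L_{i-1}\ge1/2$ and $|a_i|\le\eta/2$ for all $i$. Hypercontractivity, Markov's inequality, and a union bound give $\QQ(\sE^c)=O(n^{2-\epsilon p/2})$ for every fixed $p\ge2$. So $\QQ(\sE^c)$ is negligible. On $\sE$ the product telescopes: $\nu=\prod_iL_i/L_{i-1}=L$. Since $\nu$ and $L$ both have mean $1$, it follows that $\EE_\QQ[\nu\one_{\sE^c}]=\EE_\QQ[L\one_{\sE^c}]$. Therefore
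\[
\|\nu-L\|_1\le2\,\EE_\QQ\bigl[|L|\one_{\sE^c}\bigr]\le2\|L\|_2\,\QQ(\sE^c)^{1/2},
\]
which is negligible.
\end{proof}

Let $\Step=\Cancel\circ\Plant$, with fresh randomness at each use, and let $R=\lceil n/k\rceil\lceil\log_2n\rceil^2$.

\begin{algorithm}[H]
\caption{Quiet planting of a coloring}\label{alg:sampler}
\begin{algorithmic}[1]
\STATE Draw $X\sim\QQ$ and compute $Y=\Step^R(X)$. Record the planted sets $S_1,\dots,S_R$.
\STATE For $t=1,\dots,R$, greedily color the uncolored vertices of $S_t$ in $Y$ from a new palette.
\STATE If all vertices are colored and at most $n^{1/2+\epsilon}$ colors are used, output $Y$ and this coloring.
\STATE Otherwise, \emph{fail}: output the edgeless graph with one color.
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:color}
Algorithm~\ref{alg:sampler} fails with negligible probability.
\end{lemma}

\begin{proof}
The sets $S_t$ are independent, and each contains a given vertex with probability $k/n$. They fail to cover $[n]$ with probability at most $ne^{-Rk/n}$, which is negligible.

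Let $F$ be the set of pairs $e$ for which $\xi_e\le\eta$ in at least one round. It is independent of $S_1,\dots,S_R$, and contains each pair independently with probability at most $R\eta$. A pair inside $S_t$ is set to $+1$ in round $t$. If it is not in $F$, it keeps that value by Lemma~\ref{lem:cancel}(a). So every edge of $Y$ inside $S_t$ belongs to $F$.

Put $j=\lceil\log n\rceil$. The probability that some vertex of some $S_t$ has at least $j$ $F$-neighbors in $S_t$ is at most $RK(KR\eta)^j$. This is negligible, because $KR\eta=O(n^{-\epsilon/4}\log^2n)$. Outside this event each palette has at most $j$ colors. The total is then at most $Rj=O(n^{1/2+\epsilon/2}\log^3n)$, which is below $n^{1/2+\epsilon}$ for large $n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
Let $\PP$ be the law of the graph output by Algorithm~\ref{alg:sampler}. Given a test $\sA$, let $p_t$ be the probability that it accepts $\Step^t(X)$ for $X\sim\QQ$. By Lemma~\ref{lem:color}, it suffices to bound $|p_R-p_0|$.

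Consider the polynomial-time test that, on input $Z$, draws $t$ uniformly from $\{0,\dots,R-1\}$ and runs $\sA$ on $\Step^t(\Cancel(Z))$. Let $h(Z)$ be its acceptance probability. By the definition of $\Step$ and by Lemma~\ref{lem:cancel}(b),
\[
\EE_{X\sim\QQ}\,h(\Plant(X))=\frac1R\sum_{t=0}^{R-1}p_{t+1},\qquad
\EE_\QQ[\nu h]=\frac1R\sum_{t=0}^{R-1}p_t .
\]
Subtracting and applying Lemma~\ref{lem:visible}, we get $|p_R-p_0|\le R(\gamma+\|\nu-L\|_1)$ for large $n$. Since $R=o(n)$, this is $O(n^{-c})$.
\end{proof}

\section{Proof for the Low-Degree Lower Bound}\label{sec:lowdeg}

We first deduce Theorem~\ref{thm:indep} from Theorem~\ref{thm:moments}. To do so, we solve for the moments that a graph must have if planting a coloring in it is to give a $D$-wise independent graph. Similar multiplicative recursions appear in~\cite{SW,KVWX}, where they are used to bound low-degree correlations.

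\begin{proof}[Proof of Theorem~\ref{thm:indep}]
Take $C=4C_0$, and let $\lambda$ be as in Theorem~\ref{thm:moments}. Since $3D\le4^{\sqrt D}$, we have $D/q\le\lambda/3\le1/3$. Give the vertices independent uniform colors from $[q]$, and let $\mono\subseteq E$ be the set of monochromatic pairs.

Set $m(\emptyset)=1$, and define $m$ on $\sG$ by induction on the number of edges. For disconnected $\alpha$, take the product over components. For connected $\alpha$, define $m(\alpha)$ by the equation
\begin{equation}\label{eq:deconv}
\EE\,m(\alpha\setminus\mono)=0 .
\end{equation}
The coefficient of $m(\alpha)$ in this equation is $\Pr[\alpha\cap\mono=\emptyset]\ge1-D/q\ge2/3$. For example, a single edge gets the value $-1/(q-1)$. Equation~\eqref{eq:deconv} also holds for disconnected $\alpha\in\sG$, because its components contribute independent factors of mean zero.

Let $\rho(\alpha)$ be the number of edges in a spanning forest of $\alpha$. We claim that $|m(\alpha)|\le\lambda^{\rho(\alpha)}$. By induction it suffices to treat connected $\alpha$. If $\rho(\alpha\cap\mono)=j$, then some $j$-edge forest in $\alpha$ lies in $\mono$, an event of probability at most $(D/q)^j$. In that case also $\rho(\alpha\setminus\mono)\ge\rho(\alpha)-j$. Hence
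\[
\tfrac23|m(\alpha)|\le\sum_{j=1}^{\rho(\alpha)}(\lambda/3)^j\lambda^{\rho(\alpha)-j}\le\tfrac12\lambda^{\rho(\alpha)},
\]
which proves the claim.

Since $\rho(\alpha)=v(\alpha)-1$ for connected $\alpha$, Theorem~\ref{thm:moments} provides a random $W$ with moments $m$. Draw it independently of the colors. Set $Y_e=+1$ for $e\in\mono$, and $Y_e=W_e$ otherwise. Then $Y$ is always $q$-colorable, and $\EE Y^\alpha=\EE\,m(\alpha\setminus\mono)=0$ for all $\alpha\in\sG$.
\end{proof}

The rest of this section proves Theorem~\ref{thm:moments}. The target moments can shift the edge count by many standard deviations, so a small reweighting of $\QQ$ cannot achieve them. Instead we perturb each coordinate of a uniform $X$ by a small polynomial in the other coordinates, and tune the coefficients.

\paragraph{The construction.}
For each $\beta\in\sG$ fix an edge $\rt(\beta)\in\beta$, its \emph{root}. For a parameter $t\in\RR^{\sG}$ and $X\sim\QQ$, put
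\[
M_e=\frac{X_e}2\Bigl(1+\sum_{\beta:\,\rt(\beta)=e}2^{|\beta|}t_\beta X^\beta\Bigr),\qquad
\overline M_e=\max(-1,\min(1,M_e)).
\]
Given $X$, let the $W_e$ be independent signs with means $\overline M_e$. Then $\EE W^\alpha=\EE\overline M^\alpha$.

We control these moments through joint cumulants,
\begin{equation}\label{eq:cum}
\kappa(Z_1,\dots,Z_r)=\sum_{\Pi}(-1)^{|\Pi|-1}(|\Pi|-1)!\prod_{J\in\Pi}\EE\prod_{j\in J}Z_j ,
\end{equation}
where $\Pi$ ranges over partitions of $[r]$. We use the standard facts that $\kappa$ is multilinear, that it vanishes if $r\ge2$ and some argument is constant, and that $\EE\prod_jZ_j=\sum_\Pi\prod_{J\in\Pi}\kappa((Z_j)_{j\in J})$. Also $\sum_\Pi(|\Pi|-1)!\le r^{r-1}$, since the left side counts ordered partitions whose first block contains $1$.

For $\alpha\in\sG$ with components $\alpha_1,\dots,\alpha_r$, let
\[
\kappa_\alpha(t)=\kappa(M^{\alpha_1},\dots,M^{\alpha_r}),\qquad
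\overline\kappa_\alpha(t)=\kappa(\overline M^{\alpha_1},\dots,\overline M^{\alpha_r}).
\]
Our goal is to make $\overline\kappa_\alpha(t)$ equal to $m(\alpha)$ for connected $\alpha$, and to zero for disconnected $\alpha$.

\paragraph{Expanding the cumulants.}
A \emph{family on $\alpha$} is a set $B\subseteq\sG$ whose members have distinct roots, all lying in $\alpha$. In particular $|B|\le D$. Let $B_j$ be the set of members rooted in $\alpha_j$, and put
\[
\gamma_j=\alpha_j\oplus\bigoplus_{\beta\in B_j}\beta,\qquad c(B)=\kappa(X^{\gamma_1},\dots,X^{\gamma_r}).
\]
By multilinearity,
\begin{equation}\label{eq:expand}
\kappa_\alpha(t)=\sum_{B\text{ family on }\alpha}c(B)\,2^{-|\alpha|}\prod_{\beta\in B}2^{|\beta|}t_\beta .
\end{equation}

\begin{lemma}\label{lem:coef}
If $c(B)\ne0$, then $\bigoplus_{\beta\in B}\beta=\alpha$ and $|c(B)|\le D^{|B|-1}$. The families with $|B|\le1$ contribute exactly $t_\alpha$ to~\eqref{eq:expand}.
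\end{lemma}

\begin{proof}
A partition $\Pi$ contributes to~\eqref{eq:cum} exactly when, for each block $J$, the members of $B_J=\bigcup_{j\in J}B_j$ have symmetric difference $\bigcup_{j\in J}\alpha_j$. In that case $\bigoplus_{\beta\in B}\beta=\alpha$, every $B_J$ is nonempty, and the partition $\{B_J\}$ of $B$ determines $\Pi$. So $|c(B)|\le|B|^{|B|-1}\le D^{|B|-1}$. If $|B|\le1$, the only possibility is $B=\{\alpha\}$ with the one-block partition, which gives $c(B)=1$.
\end{proof}

We measure the size of $\beta\in\sG$ by
\[
\ell(\beta)=\begin{cases}v(\beta)-1&\text{if $\beta$ is connected,}\\ v(\beta)&\text{otherwise.}\end{cases}
\]
Thus $1\le\ell(\beta)\le2D$ and $v(\beta)\le2\ell(\beta)$. The parameter $t_\beta$ will be at most about $\lambda^{\ell(\beta)}$. Call a vertex \emph{outer} if it belongs to a member of $B$ but not to $V(\alpha)$. Summing over an outer vertex costs a factor $n$, and the next lemma pays for this with a factor $\lambda^2$.

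\begin{lemma}\label{lem:count}
If $B$ is a family on $\alpha$ with $c(B)\ne0$ and with $x$ outer vertices, then
\[
\sum_{\beta\in B}\ell(\beta)\ge\ell(\alpha)+2x .
\]
\end{lemma}

\begin{proof}
Let $\mu_j(u)$ be the number of members of $B_j$ containing the vertex $u$, and let $\mu(u)=\sum_j\mu_j(u)$. By Lemma~\ref{lem:coef}, each edge of $\alpha$ lies in an odd number of members of $B$, and every other edge lies in an even number. So $\mu\ge1$ on $V(\alpha)$ and $\mu\ge2$ on outer vertices. Write
\[
\sum_{\beta\in B}v(\beta)=v(\alpha)+2x+s,\qquad
s=\sum_{u\in V(\alpha)}(\mu(u)-1)+\sum_{u\text{ outer}}(\mu(u)-2).
\]
Let $n_{ij}$ be the number of members of $B_i$ that have a vertex in $V(\alpha_j)$, so that $n_{jj}=|B_j|$. Consider the bipartite incidence graph between $V(\alpha_j)$ and the $\sum_in_{ij}$ members of $B$ that meet it. This graph is connected, because $\alpha_j$ is connected and each of its edges lies in some member. Counting its edges gives
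\begin{equation}\label{eq:incidence}
\sum_{u\in V(\alpha_j)}(\mu(u)-1)\ge|B_j|-1+\sum_{i\ne j}n_{ij}.
\end{equation}
If $r=1$, then $s\ge|B|-1$, and so $\sum_\beta\ell(\beta)\ge\sum_\beta v(\beta)-|B|\ge v(\alpha)-1+2x$, as required.

Now let $r\ge2$. We must show that $s$ is at least the number of connected members of $B$. Let $\iota_j=1$ if $n_{ij}>0$ for some $i\ne j$, and $\iota_j=0$ otherwise. Then $\sum_{i\ne j}n_{ij}\ge\iota_j+\sum_{i\ne j}(n_{ij}-1)_+$. Call an outer vertex $u$ \emph{shared} if $\mu_j(u)>0$ for at least two indices $j$. For such a vertex, $\mu(u)-2\ge\sum_j(\mu_j(u)-1)_+$. Summing~\eqref{eq:incidence} over $j$ and regrouping, we obtain
\[
s\ge\sum_{j=1}^r\bigl(|B_j|-1+\iota_j+y_j\bigr),\qquad
y_j=\sum_{i\ne j}(n_{ji}-1)_++\sum_{u\text{ shared}}(\mu_j(u)-1)_+ .
\]
The $j$th summand is at least the number of connected members of $B_j$ if $\iota_j=1$, or if $B_j$ has a disconnected member. So assume that $\iota_j=0$ and that all members of $B_j$ are connected. It remains to prove that $y_j\ge1$.

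Since $\iota_j=0$, edges that meet $V(\alpha_j)$ occur in no member outside $B_j$. By the parity condition, $V(\gamma_j)$ is therefore disjoint from $V(\alpha_j)$. Also $\gamma_j\ne\emptyset$, since otherwise $c(B)$ would have a constant argument. The union of $\alpha_j$ and the members of $B_j$ is connected and contains $\gamma_j$. In this union, take a shortest path from $V(\alpha_j)$ to $V(\gamma_j)$, and let $u\in V(\gamma_j)$ be its endpoint. The last edge of the path is in neither $\gamma_j$ nor $\alpha_j$, so it lies in a positive even number of members of $B_j$. Hence $\mu_j(u)\ge2$.

If $u\in V(\alpha_i)$ for some $i\ne j$, then $n_{ji}\ge2$, and so $y_j\ge1$. Otherwise $u$ is outer. An edge of $\gamma_j$ at $u$ then lies in an odd number of members of $B_j$ and in an even number of members of $B$. So $u$ is shared, and again $y_j\ge1$.
\end{proof}

\paragraph{The weights.}
Lemma~\ref{lem:count} can hold with equality, so we need a further gain to sum over families. We get it by letting the base of $\lambda^{\ell(\beta)}$ grow slowly with $\ell(\beta)$. For $j\ge1$ set
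\[
z_j=j^{1/2}D^{-1/4},\qquad H_j=\sqrt D\,\min(z_j,z_j^{-1}),\qquad
\lambda_j=\lambda\exp\Bigl(A\sqrt D\,\frac{z_j}{1+z_j}\Bigr),
\]
and let $w(\beta)=\lambda_{\ell(\beta)}^{\ell(\beta)}$. Here $A>96$ is an absolute constant, large enough that
\begin{equation}\label{eq:A}
4D^5\exp\bigl(-(A/12-8)D^{1/4}/2\bigr)\le1/6\qquad\text{for all }D\ge1 .
\end{equation}
Put $\Lambda=\lambda e^{(A+8)\sqrt D}$. Recalling that $\lambda=C_0^{-\sqrt D}n^{-1/2}$, we then choose the absolute constant $C_0$ so large that, for all $n$ and $D$,
\begin{equation}\label{eq:C0}
\lambda e^{2A\sqrt D}\le(2n)^{-1/2},\qquad 20D^2\Lambda\sqrt n\le1,\qquad 4\Lambda\le\sqrt\lambda\le\frac1{4D}.
\end{equation}

\begin{lemma}\label{lem:weights}
For all integers $j\ge1$:
\begin{itemize}
\item[(a)] $4\lambda\le\lambda_j\le\lambda_{j+1}\le\lambda e^{A\sqrt D}$ and $H_j\le\sqrt D$. If $j\le2D$, then $H_j\ge D^{1/4}/2$.
\item[(b)] $\lambda_j/\lambda_{2j}\le e^{-AH_j/12}$.
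\item[(c)] $\lambda_{j+1}^{j+1}\le(2n)^{-1/2}\lambda_j^j$.
\item[(d)] The sum of $4^{|\beta|}$ over all $\beta\subseteq\binom{[2j]}2$ with $|\beta|\le D$ is at most $e^{8jH_j}$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (a) follows from the definitions and from $\lambda_1\ge\lambda e^{A/2}$. For (b), write $z=z_j$. Then
\[
\frac{z_{2j}}{1+z_{2j}}-\frac z{1+z}=\frac{(\sqrt2-1)z}{(1+z)(1+\sqrt2z)}\ge\frac{\min(z,z^{-1})}{12}.
\]
For (c), the derivative of $z_j/(1+z_j)$ in a real variable $j$ is $z_j/(2j(1+z_j)^2)\le1/(8j)$. Therefore $\lambda_{j+1}(\lambda_{j+1}/\lambda_j)^j\le\lambda e^{2A\sqrt D}$, and we apply~\eqref{eq:C0}.

For (d), and any $\theta\in(0,1]$, the sum is at most $\theta^{-D}(1+4\theta)^{2j^2}\le\exp(D\log(1/\theta)+8\theta j^2)$. Note that $j=\sqrt Dz^2$. If $z\le1$, take $\theta=1$; the exponent is $8j\sqrt Dz^2\le8jH_j$. If $z>1$, take $\theta=z^{-4}$; the exponent is $D(4\log z+8)\le8Dz=8jH_j$.
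\end{proof}

Let $\mathcal T=\{t\in\RR^\sG:|t_\beta|\le w(\beta)\text{ for all }\beta\}$. The next two lemmas show that $t\mapsto\overline\kappa(t)$ is close to the identity on this box.

\begin{lemma}\label{lem:main}
For $t\in\mathcal T$ and $\alpha\in\sG$, we have $|\kappa_\alpha(t)-t_\alpha|\le w(\alpha)/2$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:coef}, we must bound the terms of~\eqref{eq:expand} with $c(B)\ne0$ and $B=\{\beta_1,\dots,\beta_b\}$, $b\ge2$. Write $\ell_i=\ell(\beta_i)$, order the members so that $\ell_1$ is largest, and let $N=\sum_i\ell_i$. Let $x$ be the number of outer vertices.

For $i\ge2$ we have $2\ell_i\le N$. Using Lemma~\ref{lem:weights}(a,b), and then Lemmas~\ref{lem:count} and~\ref{lem:weights}(c), we get
\[
\prod_{i=1}^bw(\beta_i)\le\lambda_N^N\prod_{i=2}^be^{-A\ell_iH_{\ell_i}/12}
\le w(\alpha)(2n)^{-x}\prod_{i=2}^be^{-A\ell_iH_{\ell_i}/12}.
\]
Since $\beta_1=\alpha\oplus\beta_2\oplus\dots\oplus\beta_b$, we also have $2^{-|\alpha|}\prod_{i=1}^b2^{|\beta_i|}\le\prod_{i=2}^b4^{|\beta_i|}$. Together with $|c(B)|\le D^{b-1}$, this bounds the absolute value of the term by
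\[
w(\alpha)(2n)^{-x}\prod_{i=2}^b\psi(\beta_i),\qquad\text{where}\quad
\psi(\beta)=D\,4^{|\beta|}e^{-A\ell(\beta)H_{\ell(\beta)}/12}.
\]

There are at most $n^x$ choices for the set of outer vertices. Fix one that occurs, and let $V^*$ be its union with $V(\alpha)$. Then $|V^*|\le2D^2$, because $V^*$ is covered by at most $D$ graphs with at most $2D$ vertices each. A graph $\beta$ on $V^*$ with $\ell(\beta)=j$ can be described by a list of $2j$ vertices of $V^*$, allowing repeats, and a graph on $[2j]$ with $|\beta|$ edges. So Lemma~\ref{lem:weights}(a,d) and~\eqref{eq:A} give
\[
\sum_{\beta\in\sG:\,V(\beta)\subseteq V^*}\psi(\beta)\le\sum_{j=1}^{2D}D\,(2D^2)^{2j}e^{-(A/12-8)jH_j}\le\sum_{j\ge1}6^{-j}=\frac15 .
\]
The sequence $\beta_2,\dots,\beta_b$ determines $B$. Therefore
\[
|\kappa_\alpha(t)-t_\alpha|\le w(\alpha)\sum_{x\ge0}2^{-x}\sum_{b\ge2}5^{-(b-1)}=\frac{w(\alpha)}2 .\qedhere
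\]
\end{proof}

\begin{lemma}\label{lem:clip}
For $t\in\mathcal T$ and $\alpha\in\sG$, we have $|\overline\kappa_\alpha(t)-\kappa_\alpha(t)|\le w(\alpha)/4$.
\end{lemma}

\begin{proof}
Fix $e\in E$. Write $M_e-X_e/2=\sum_Uf_U$, where $U$ ranges over subsets of $[n]\setminus e$ with $|U|\le2D$, and
\[
f_U=\sum_{\beta:\ \rt(\beta)=e,\ V(\beta)=e\cup U}2^{|\beta|-1}t_\beta X^{\beta\setminus\{e\}} .
\]
If $|U|=i$, each $\beta$ in this sum has $\ell(\beta)\ge i+1$. Lemma~\ref{lem:weights}(a), and part (d) with $j=i+1$, then give $|f_U|\le\Lambda^{i+1}$ pointwise.

Let $p=10D$, and let $U_1,\dots,U_p$ have size $i\ge1$. If some vertex lies in exactly one of these sets, then $\EE[f_{U_1}\cdots f_{U_p}]=0$. Indeed, every monomial of that factor contains an edge at the vertex, and no other factor involves such an edge. For the remaining tuples the union has at most $pi/2$ vertices, so there are at most $n^{pi/2}(pi/2)^{pi}$ of them. By~\eqref{eq:C0},
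\[
\Bigl\|\sum_{|U|=i}f_U\Bigr\|_p\le\Lambda\,(10D^2\Lambda\sqrt n)^i\le\Lambda2^{-i},
\]
and this bound also holds for $i=0$. Hence $\|M_e-X_e/2\|_p\le2\Lambda$. It follows that $\|M_e\|_p\le1$, and that
\[
\Pr[\overline M_e\ne M_e]\le\Pr\bigl[|M_e-X_e/2|>1/2\bigr]\le(4\Lambda)^p\le\lambda^{5D}.
\]

For any $\beta\in\sG$, H\"older's inequality gives $\|M^\beta\|_2\le1$, and clearly $|\overline M^\beta|\le1$. By Cauchy--Schwarz, $|\EE\overline M^\beta-\EE M^\beta|\le2\sqrt D\,\lambda^{5D/2}$. Each product in~\eqref{eq:cum} has at most $D$ factors, all bounded by $1$ in absolute value, and the coefficients have total absolute value at most $D^{D-1}$. Thus
\[
|\overline\kappa_\alpha(t)-\kappa_\alpha(t)|\le2\sqrt D\,D^D\lambda^{5D/2}\le\lambda^{2D}\le w(\alpha)/4,
\]
where we used $\sqrt\lambda\le1/(4D)$ and Lemma~\ref{lem:weights}(a).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:moments}]
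Let $m^\circ(\alpha)=m(\alpha)$ for connected $\alpha$, and $m^\circ(\alpha)=0$ otherwise. By the hypothesis and Lemma~\ref{lem:weights}(a), $|m^\circ(\alpha)|\le w(\alpha)/4$. Define the continuous map
\[
\Phi(t)_\alpha=t_\alpha-\overline\kappa_\alpha(t)+m^\circ(\alpha).
\]
By Lemmas~\ref{lem:main} and~\ref{lem:clip}, $|\Phi(t)_\alpha|\le(\frac12+\frac14+\frac14)w(\alpha)$ for $t\in\mathcal T$. So $\Phi$ maps the compact convex set $\mathcal T$ to itself, and it has a fixed point $t$ by Brouwer's theorem. At this point $\overline\kappa_\alpha(t)=m^\circ(\alpha)$ for every $\alpha\in\sG$.

Let $\alpha\in\sG$ have components $\alpha_1,\dots,\alpha_r$. When we expand its moment in cumulants, only the partition into singletons can contribute:
\[
\EE W^\alpha=\EE\overline M^\alpha=\sum_\Pi\prod_{J\in\Pi}m^\circ\Bigl(\bigcup_{j\in J}\alpha_j\Bigr)=\prod_{j=1}^rm(\alpha_j)=m(\alpha).\qedhere
\]
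\end{proof}

\begin{thebibliography}{BBKMW21}

\bibitem[AN08]{AN}
N.~Alon and A.~Nussboim. $k$-wise independent random graphs. In \emph{FOCS}, 2008. arXiv:0804.1268.

\bibitem[BBH18]{BBH}
M.~Brennan, G.~Bresler, and W.~Huleihel. Reducibility and computational lower bounds for problems with planted sparse structure. In \emph{COLT}, 2018.

\bibitem[BBKMW21]{BBKMW}
A.~S. Bandeira, J.~Banks, D.~Kunisky, C.~Moore, and A.~S. Wein. Spectral planting and the hardness of refuting cuts, colorability, and communities in random graphs. In \emph{COLT}, 2021. arXiv:2008.12237.

\bibitem[BHJK25]{BHJK}
R.-D. Buhai, J.-T. Hsieh, A.~Jain, and P.~K. Kothari. The quasi-polynomial low-degree conjecture is false. In \emph{FOCS}, 2025.

\bibitem[BJ23]{BJ}
G.~Bresler and T.~Jiang. Algorithmic decorrelation and planted clique in dependent random graphs: the case of extra triangles. In \emph{FOCS}, 2023.

\bibitem[BKW20]{BKW}
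A.~S. Bandeira, D.~Kunisky, and A.~S. Wein. Computational hardness of certifying bounds on constrained PCA problems. In \emph{ITCS}, 2020.

\bibitem[Bol88]{Bol}
B.~Bollob\'as. The chromatic number of random graphs. \emph{Combinatorica}, 8(1):49--55, 1988.

\bibitem[DKWB21]{DKWB}
Y.~Ding, D.~Kunisky, A.~S. Wein, and A.~S. Bandeira. The average-case time complexity of certifying the restricted isometry property. \emph{IEEE Transactions on Information Theory}, 67(11):7355--7361, 2021.

\bibitem[FK81]{FK}
Z.~F\"uredi and J.~Koml\'os. The eigenvalues of random symmetric matrices. \emph{Combinatorica}, 1(3):233--241, 1981.

\bibitem[Hop18]{Hop}
S.~B. Hopkins. \emph{Statistical Inference and the Sum of Squares Method}. PhD thesis, Cornell University, 2018.

\bibitem[HS24]{HS}
S.~Hirahara and N.~Shimizu. Planted clique conjectures are equivalent. In \emph{STOC}, pages 358--366, 2024.

\bibitem[KLPR26]{KLPR}
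P.~Kothari, A.~Louis, R.~Paul, and P.~Raghavendra. Improved certificates for independence number in semirandom hypergraphs. arXiv:2603.08693, 2026.

\bibitem[KM21]{KM}
P.~K. Kothari and P.~Manohar. A stress-free sum-of-squares lower bound for coloring. In \emph{CCC}, 2021. arXiv:2105.07517.

\bibitem[KV02]{KV}
M.~Krivelevich and V.~H. Vu. Approximating the independence number and the chromatic number in expected polynomial time. \emph{Journal of Combinatorial Optimization}, 6(2):143--155, 2002.

\bibitem[KVWX23]{KVWX}
P.~K. Kothari, S.~S. Vempala, A.~S. Wein, and J.~Xu. Is planted coloring easier than planted clique? In \emph{COLT}, 2023. arXiv:2303.00252.

\bibitem[KWB19]{KWB}
D.~Kunisky, A.~S. Wein, and A.~S. Bandeira. Notes on computational hardness of hypothesis testing: predictions using the low-degree likelihood ratio. arXiv:1907.11636, 2019.

\bibitem[Mar86]{Mar}
K.~Marton. A simple proof of the blowing-up lemma. \emph{IEEE Transactions on Information Theory}, 32(3):445--446, 1986.

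\bibitem[NR25]{NR}
A.~Nagda and P.~Raghavendra. On optimal distinguishers for planted clique. arXiv:2505.01990, 2025.

\bibitem[O'D14]{OD}
R.~O'Donnell. \emph{Analysis of Boolean Functions}. Cambridge University Press, 2014.

\bibitem[PX25]{PX}
A.~Potechin and J.~Xu. Sum-of-squares lower bounds for coloring random graphs. In \emph{STOC}, 2025.

\bibitem[SW22]{SW}
T.~Schramm and A.~S. Wein. Computational barriers to estimation from low-degree polynomials. \emph{Annals of Statistics}, 50(3):1833--1858, 2022.

\end{thebibliography}

\end{document}
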